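\documentclass[11pt]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Path partitions and colourings of directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, for every $k$, the vertices of any directed graph can be partitioned into directed paths $P_1,\ldots,P_m$ such that $\sum_i \min\{|P_i|,k\}$ is at most the order of a largest $k$-colourable induced subgraph. This proves a conjecture of Linial from 1981. We also prove his dual conjecture, which extends the Gallai-Hasse-Roy-Vitaver theorem to any number of disjoint paths.
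\end{abstract}

\section{Introduction}\label{sec:intro}

A recurring theme in combinatorics is that a structure which cannot be covered by few chains must contain many mutually unrelated elements. The prototype is the theorem of Dilworth \cite{dilworth}, according to which the least number of chains that cover a finite poset equals the size of its largest antichain. The statement remains true, and is easier to prove, when the roles of chains and antichains are exchanged.

Here we are concerned with such results for directed graphs. All our directed graphs are finite and have no loops, but two vertices may be joined in both directions. A \emph{path} is always directed and may consist of a single vertex, and $|P|$ denotes the number of vertices of a path $P$. A set of vertices is \emph{independent} if it spans no edge, and a \emph{proper colouring} is a partition of the vertex set into independent sets. A poset can be viewed as a transitive acyclic directed graph, whose paths are the chains and whose independent sets are the antichains.

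Without transitivity a path can meet an independent set many times, so the two equalities above fail. In each of them, however, the non-trivial inequality survives. Gallai and Milgram \cite{gallai-milgram} proved that a directed graph with independence number $\alpha$ can be partitioned into at most $\alpha$ paths. The Gallai-Hasse-Roy-Vitaver theorem \cite{gallai,hasse,roy,vitaver} says that a directed graph whose longest path has $\lambda$ vertices can be properly coloured with $\lambda$ colours.

For posets much more is known. To state it, let $D$ be a directed graph and let $k$ and $t$ be positive integers. We write $\alpha_k(D)$ for the largest number of vertices that can be covered by $k$ independent sets, and $\lambda_t(D)$ for the largest number of vertices that can be covered by at most $t$ vertex-disjoint paths. We also set
$$\pi_k(D)=\min_{\cP}\sum_{P\in\cP}\min\{|P|,k\} \qquad\text{and}\qquad \chi_t(D)=\min_{\mathcal C}\sum_{C\in\mathcal C}\min\{|C|,t\},$$
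where $\cP$ ranges over the partitions of $V(D)$ into paths and $\mathcal C$ ranges over the proper colourings of $D$. If $D$ is a poset, then $\pi_k(D)=\alpha_k(D)$ by the theorem of Greene and Kleitman \cite{greene-kleitman}, and $\chi_t(D)=\lambda_t(D)$ by a theorem of Greene \cite{greene}.

Do the non-trivial inequalities again hold for all directed graphs? In 1981 Linial \cite{linial} conjectured that they do, that is, that
$$\pi_k(D)\le\alpha_k(D)\qquad\text{and}\qquad\chi_t(D)\le\lambda_t(D)$$
for every directed graph $D$. These statements are known as \emph{Linial's conjecture} and \emph{Linial's dual conjecture}. The cases $k=1$ and $t=1$ are the Gallai-Milgram and the Gallai-Hasse-Roy-Vitaver theorems, respectively.

The first inequality is easy to obtain up to a factor of $2$. Indeed, remove a largest independent set from $D$, and repeat until $k$ sets have been removed. At most $\alpha_k(D)$ vertices are deleted, and what remains has independence number at most $\alpha_k(D)/k$. Partitioning the remainder by the Gallai-Milgram theorem, and regarding each deleted vertex as a path, we get $\pi_k(D)\le 2\alpha_k(D)$.

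The exact inequalities have proved more elusive. Both hold for acyclic graphs, even in stronger forms, by work of Linial \cite{linial}, Aharoni, Hartman and Hoffman \cite{ahh}, Cameron \cite{cameron} and Saks \cite{saks}. Berge \cite{berge} proposed a strengthening of Linial's conjecture, which was proved for $k=2$ by Berger and Hartman \cite{berger-hartman} and for $k\ge\lambda_1(D)-3$ by Herskovics \cite{herskovics}. Building on the work of Bessy and Thomass\'e \cite{bessy-thomasse}, Seb\H{o} \cite{sebo} obtained a version of the Greene-Kleitman theorem for strongly connected graphs, in which disjoint paths are replaced by cycles that may overlap. Recently, de Paula Silva, da Silva and Lee \cite{silva} proved relaxations of both conjectures in which independent sets are replaced by sets spanning no directed cycle. We refer to the survey \cite{hartman} for further special cases. To the best of our knowledge, both conjectures have remained open in general. Our main result settles the first of them.

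\begin{thm}\label{thm:main}
Every directed graph $D$ satisfies $\pi_k(D)\le\alpha_k(D)$ for every positive integer $k$.
\end{thm}

The same approach also settles the second.

\begin{thm}\label{thm:dual}
Every directed graph $D$ satisfies $\chi_t(D)\le\lambda_t(D)$ for every positive integer $t$.
\end{thm}

Both theorems hold with equality for all posets. We deduce Theorem \ref{thm:dual} from a statement that treats all values of $k$ and $t$ at once. A \emph{partition} of an integer $n$ is a sequence $\mu_1\ge\mu_2\ge\ldots$ of non-negative integers with sum $n$, and its \emph{conjugate} $\mu^*$ is given by $\mu^*_j=|\{i:\mu_i\ge j\}|$. Greene \cite{greene} showed that for a poset the increments of the sequences $(\lambda_t)$ and $(\alpha_k)$ form conjugate partitions. We extend this as follows.

\begin{thm}\label{thm:shape}
For every directed graph $D$ on $n$ vertices there is a partition $\mu$ of $n$ such that, for all positive integers $t$ and $k$,
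$$\lambda_t(D)\ge\mu_1+\ldots+\mu_t\qquad\text{and}\qquad\alpha_k(D)\ge\mu^*_1+\ldots+\mu^*_k.$$
\end{thm}

Theorem \ref{thm:shape} has a consequence in Ramsey theory. It is well known that a tournament on more than $xy$ vertices, with edges coloured red and blue, contains a red path on $x+1$ vertices or a blue path on $y+1$ vertices. Since $\mu_1\mu_1^*\ge n$ for every partition $\mu$ of $n$, this is contained in the case $t=k=1$ of the next statement.

\begin{cor}\label{cor:ramsey}
For every red-blue colouring of the edges of a tournament on $n$ vertices there is a partition $\mu$ of $n$ with the following property. For every $t$, some $t$ or fewer disjoint red paths cover at least $\mu_1+\ldots+\mu_t$ vertices, and for every $k$, some $k$ or fewer disjoint blue paths cover at least $\mu^*_1+\ldots+\mu^*_k$ vertices.
\end{cor}

Our argument has a parallel in the work of Buci\'c, Letzter and Sudakov \cite{bls} on monochromatic paths in random tournaments. In a key step of their proof they order the vertices so that the backward edges of one colour are under control, and then argue much as if this colour were acyclic. The control ultimately comes from depth-first search (DFS), which they use, following Ben-Eliezer, Krivelevich and Sudakov \cite{bks}, to relate paths to pairs of sets with no edges from the first to the second. We also order the vertices, but take the order from the search itself. There may then be many backward edges, yet each of them closes a cycle with a path of the DFS forest. We discard them all and treat the remaining acyclic graph by linear programming duality, in the spirit of \cite{ahh,cameron,frank}. This produces $k$ pairs of sets with no remaining edges from the first to the second. The main new step, Lemma \ref{lem:key}, extracts from each such pair a large set which is independent in the original graph.

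\subsection{Organisation of the paper}
Section \ref{sec:prelims} collects the standard facts on depth-first search and matchings that we use. In Section \ref{sec:main} we prove a weighted version of Theorem \ref{thm:main}. Theorems \ref{thm:dual} and \ref{thm:shape} and Corollary \ref{cor:ramsey} are derived from it in Section \ref{sec:packing}. Section \ref{sec:conclusion} discusses algorithms and the problems that remain open.

We write $uv$ for an edge directed from $u$ to $v$, and $[k]=\{1,\ldots,k\}$. A \emph{path system} is a possibly empty family $\cP$ of vertex-disjoint paths, and $V(\cP)$ is the set of vertices it covers. Independent sets may be empty, and we put $\lambda_0(D)=0$.

\section{Preliminaries}\label{sec:prelims}

Everything in this section is known. We include the short proofs, with the exception of Egerv\'ary's theorem.

An \emph{out-forest} is a vertex-disjoint union of rooted trees whose edges are directed away from the roots. If $u\ne v$ and an out-forest contains a path from $u$ to $v$, then $u$ is an \emph{ancestor} of $v$ and $v$ is a \emph{descendant} of $u$. In particular, no vertex is its own descendant. Since all in-degrees in an out-forest are at most $1$, of any two of its paths that end at the same vertex, one is a final segment of the other.

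\begin{defn}\label{def:dfs}
A spanning subgraph $G$ of a directed graph $D$ is a \emph{DFS subgraph} of $D$ if it is acyclic and contains a spanning out-forest $F$ such that, for every edge $uv$ of $D$ that is not in $G$, the vertex $u$ is a descendant of $v$ in $F$.
\end{defn}

The next lemma records the usual classification of edges by depth-first search (see Tarjan \cite{tarjan}). The procedure is the one used in \cite{bks,bls}, except that we run it to the end.

\begin{lem}\label{lem:dfs}
Every directed graph $D$ has a DFS subgraph.
\end{lem}

\begin{proof}
We maintain a partition of $V(D)$ into \emph{unvisited}, \emph{active} and \emph{finished} vertices, and an out-forest $F$ on the active and finished vertices, in which the active vertices form a path $P$. Initially all vertices are unvisited. Until all vertices are finished, we do the following. If $P$ is empty, we make some unvisited vertex active and add it to $F$ as a new root. Otherwise, let $u$ be the last vertex of $P$. If $u$ has an unvisited out-neighbour $v$, we make $v$ active and add the edge $uv$ to both $P$ and $F$. If it has none, we delete $u$ from $P$ and declare it finished. Each vertex changes its status exactly twice, so the procedure terminates.

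Let $G$ be the spanning subgraph of $D$ formed by the edges $uv$ for which $v$ is finished before $u$. Clearly $G$ is acyclic. It contains $F$, because a vertex leaves $P$ before its parent does. Now let $uv$ be an edge of $D$ that is not in $G$, and consider the moment just before $u$ is finished. Then $u$ is the last vertex of $P$, and $v$ is neither finished nor unvisited. Hence $v$ precedes $u$ on $P$, and so $u$ is a descendant of $v$.
\end{proof}

Path systems in acyclic graphs can be encoded by matchings. Given a directed graph $G$, let $H(G)$ be the undirected bipartite graph with parts $\{v^+:v\in V(G)\}$ and $\{v^-:v\in V(G)\}$, which has an edge $u^+v^-$ for every edge $uv$ of $G$ and an edge $v^+v^-$ for every vertex $v$ of $G$. We call the edges of the second kind \emph{idle}.

\begin{obs}\label{obs:matchings}
Let $G$ be an acyclic directed graph on $n$ vertices. There is a bijection between the path systems $\cP$ of $G$ and the matchings $M$ of $H(G)$, under which $|\cP|=n-|M|$, and $v\notin V(\cP)$ if and only if $v^+v^-\in M$.
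\end{obs}

\begin{proof}
Given $\cP$, let $M$ consist of the edges $u^+v^-$ for which $uv$ is an edge of a path in $\cP$, together with the idle edges $v^+v^-$ for $v\notin V(\cP)$. This is a matching of size $(|V(\cP)|-|\cP|)+(n-|V(\cP)|)=n-|\cP|$.

Conversely, given $M$, let $L$ be the set of vertices $v$ with $v^+v^-\in M$. The other edges of $M$ correspond to a spanning subgraph of $G-L$ in which all in-degrees and out-degrees are at most $1$. As $G$ is acyclic, the components of this subgraph are paths, and they form a path system. The two constructions are inverse to each other.
\end{proof}

We shall use the following duality theorem for weighted bipartite matchings (see also \cite[Chapter~17]{schrijver}).

\begin{thm}[Egerv\'ary \cite{egervary}]\label{thm:egervary}
Let $H$ be a bipartite graph in which every edge $e$ has a non-negative integer weight $c(e)$. Then the maximum weight of a matching in $H$ equals the minimum of $\sum_{a\in V(H)}y(a)$ over all functions $y:V(H)\to\mathbb Z_{\ge0}$ such that $y(a)+y(b)\ge c(ab)$ for every edge $ab$ of $H$.
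\end{thm}

Finally, in Section \ref{sec:packing} we need the concavity of $\lambda_t$ for acyclic graphs (see Gansner \cite{gansner} and Saks \cite{saks}).

\begin{lem}\label{lem:concave}
Let $G$ be an acyclic directed graph on $n$ vertices. Then the numbers $\mu_t=\lambda_t(G)-\lambda_{t-1}(G)$, for $t\ge1$, form a partition of $n$.
\end{lem}

\begin{proof}
The numbers $\mu_t$ are non-negative, they vanish for $t>n$, and their sum is $n$. So it suffices to show that $2\lambda_t(G)\ge\lambda_{t-1}(G)+\lambda_{t+1}(G)$ for $1\le t\le n-1$.

A path system with fewer than $n$ paths either misses a vertex or has a path with at least one edge. By adding the vertex as a new path, or deleting the edge, we increase the number of paths by one without uncovering any vertex. Hence, for $0\le s\le n$, the value $\lambda_s(G)$ is attained by a system of exactly $s$ paths. By Observation \ref{obs:matchings}, $n-\lambda_s(G)$ is therefore the least number of idle edges in a matching of size $n-s$ in $H(G)$.

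Let $M$ and $M'$ be matchings attaining this minimum for $s=t-1$ and $s=t+1$, respectively. As $|M|>|M'|$, some component of their symmetric difference is a path with one more edge in $M$ than in $M'$. Exchanging the edges of $M$ and $M'$ along this component gives two matchings of size $n-t$, with the same total number of idle edges as before. Thus $2(n-\lambda_t(G))\le (n-\lambda_{t-1}(G))+(n-\lambda_{t+1}(G))$, which is the required inequality.
\end{proof}

\section{Main result}\label{sec:main}

We prove a version of Theorem \ref{thm:main} which is stronger in two ways. The vertices may carry weights, and the paths can be found inside any given DFS subgraph. The second feature, which lets us use one acyclic graph for all $k$, is what we need in the next section.

\begin{thm}\label{thm:general}
Let $G$ be a DFS subgraph of a directed graph $D$, let $k$ be a positive integer and let $w:V(D)\to\{0,1,\ldots,k\}$. Then there are a path system $\cP$ in $G$ and sets $I_1,\ldots,I_k$, each independent in $D$, such that every vertex $v$ belongs to at most $w(v)$ of these sets and
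$$k|\cP|+\sum_{v\notin V(\cP)}w(v)\le\sum_{i=1}^k|I_i|.$$
\end{thm}

To deduce Theorem \ref{thm:main}, take $G$ from Lemma \ref{lem:dfs} and let $w(v)=1$ for every $v$. The sets $I_i$ are then disjoint, so the right-hand side is at most $\alpha_k(D)$. Adding every uncovered vertex to $\cP$ as a one-vertex path, we obtain a partition of $V(D)$ into paths which shows that the left-hand side is at least $\pi_k(D)$.

The heart of the proof is the following lemma. If $G$ has no edge from $X$ to $Y$, then $X\cap Y$ is independent in $G$, but it may span many edges of $D$. The lemma shows that we can destroy all of these edges by giving up at most one vertex of $X\cap Y$ for each vertex outside $X\cup Y$.

\begin{lem}\label{lem:key}
Let $G$ be a DFS subgraph of a directed graph $D$ on $n$ vertices. Let $X$ and $Y$ be sets of vertices, not necessarily disjoint, such that $G$ has no edge $xy$ with $x\in X$ and $y\in Y$. Then there is a set $I\subseteq X\cap Y$ which is independent in $D$ and satisfies $|I|\ge|X|+|Y|-n$.
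\end{lem}

\begin{proof}
Let $F\subseteq G$ be an out-forest as in Definition \ref{def:dfs}. Put $U=X\cap Y$ and $B=V(D)\setminus(X\cup Y)$, so that
$$|X|+|Y|-n=|U|-|B|.$$
Let $I$ be the set of vertices of $U$ that have no descendant in $U$.

\begin{claim}\label{claim:independent}
The set $I$ is independent in $D$.
\end{claim}

\begin{proof}
Suppose that $uv$ is an edge of $D$ with $u,v\in I$. As $u\in X$ and $v\in Y$, this edge is not in $G$. So $u$ is a descendant of $v$ that lies in $U$, which contradicts $v\in I$.
\end{proof}

\begin{claim}\label{claim:injection}
There is an injection $f:U\setminus I\to B$.
\end{claim}

\begin{proof}
Let $u\in U\setminus I$. Choose a descendant $u'\in U$ of $u$, and let $x_0x_1\ldots x_m$ be the path in $F$ from $x_0=u$ to $x_m=u'$, where $m\ge1$. Since $x_{m-1}x_m$ is an edge of $G$ and $x_m\in Y$, we have $x_{m-1}\notin X$. Let $j$ be the least index with $x_j\notin X$. As $x_0\in X$, we have $j\ge1$. Now $x_{j-1}\in X$ and $x_{j-1}x_j$ is an edge of $G$, so $x_j\notin Y$. Hence $x_j\in B$. We define $f(u)=x_j$ and $Q_u=x_0\ldots x_j$. Note that every vertex of $Q_u$, other than the last, is in $X$.

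Suppose that $f(u)=f(v)$ for distinct $u,v\in U\setminus I$. The paths $Q_u$ and $Q_v$ of $F$ end at the same vertex, so without loss of generality $Q_v$ is a final segment of $Q_u$. As $v\ne u$, the vertex $v$ has a predecessor $x$ on $Q_u$. Then $xv$ is an edge of $G$ with $x\in X$ and $v\in Y$, a contradiction.
\end{proof}

By Claim \ref{claim:injection} we have $|I|\ge|U|-|B|$, which together with Claim \ref{claim:independent} proves the lemma.
\end{proof}

It remains to find $k$ suitable pairs $(X,Y)$. They will be the level sets of an optimal function in Egerv\'ary's theorem.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $V=V(D)$ and $n=|V|$. In the bipartite graph $H(G)$, give each idle edge $v^+v^-$ the weight $k-w(v)$, and every other edge the weight $k$. Let $M$ be a matching of maximum weight, denote this weight by $W$, and let $\cP$ be the path system of $G$ that corresponds to $M$. By Observation \ref{obs:matchings}, we have $W=k(n-|\cP|)-\sum_{v\notin V(\cP)}w(v)$, that is,
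\begin{equation}\label{eq:primal}
k|\cP|+\sum_{v\notin V(\cP)}w(v)=kn-W.
\end{equation}

Let $y$ be a function attaining the minimum in Theorem \ref{thm:egervary}, so that its values sum to $W$. As no edge has weight more than $k$, minimality implies that all values of $y$ are at most $k$. For $v\in V$ put
$$p(v)=y(v^+)\qquad\text{and}\qquad q(v)=k-y(v^-).$$
These are integers between $0$ and $k$. The conditions on $y$ now read
\begin{align}
q(v)&\le p(u) &&\text{for every edge $uv$ of $G$,}\label{eq:edge}\\
q(v)-p(v)&\le w(v) &&\text{for every $v\in V$,}\label{eq:vertex}
\end{align}
and we have
\begin{equation}\label{eq:dual}
\sum_{v\in V}\big(q(v)-p(v)\big)=kn-W.
\end{equation}

For $i\in[k]$, define
$$X_i=\{v\in V:p(v)<i\}\qquad\text{and}\qquad Y_i=\{v\in V:q(v)\ge i\}.$$
By \eqref{eq:edge}, $G$ has no edge from $X_i$ to $Y_i$. So Lemma \ref{lem:key} provides a set $I_i\subseteq X_i\cap Y_i$, independent in $D$, with $|I_i|\ge|X_i|+|Y_i|-n$. If $v\in I_i$ then $p(v)<i\le q(v)$, and by \eqref{eq:vertex} this holds for at most $w(v)$ values of $i$.

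Finally, a vertex $v$ lies in exactly $k-p(v)$ of the sets $X_i$ and in exactly $q(v)$ of the sets $Y_i$. Therefore
$$\sum_{i=1}^k|I_i|\ge\sum_{i=1}^k\big(|X_i|+|Y_i|-n\big)=\sum_{v\in V}\big(k-p(v)+q(v)\big)-kn=\sum_{v\in V}\big(q(v)-p(v)\big).$$
By \eqref{eq:primal} and \eqref{eq:dual}, the last sum equals $k|\cP|+\sum_{v\notin V(\cP)}w(v)$, and the theorem follows.
\end{proof}

We remark that the usual proof of the Gallai-Hasse-Roy-Vitaver theorem also passes to an acyclic subgraph, and there any maximal one will do. That is not the case here, even for $k=1$. Let $D$ consist of $m\ge2$ directed triangles $u_izv_i$ which share only the vertex $z$, so that $\alpha_1(D)=m$. Deleting the edges $v_iu_i$ leaves a maximal acyclic subgraph, and this subgraph cannot be partitioned into fewer than $2m-1$ paths.

\section{The dual conjecture}\label{sec:packing}

Theorem \ref{thm:general} does not let us prescribe the number of paths, whereas in Theorem \ref{thm:dual} this number is given. We get round this by applying Lemma \ref{lem:concave} to a DFS subgraph. We shall use the identity
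\begin{equation}\label{eq:conjugate}
\mu_1^*+\ldots+\mu_k^*=\sum_{i\ge1}\min\{\mu_i,k\},
\end{equation}
which holds for every partition $\mu$ because both sides count the pairs $(i,j)$ of positive integers with $j\le k$ and $j\le\mu_i$.

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Let $G$ be a DFS subgraph of $D$, and put $\mu_t=\lambda_t(G)-\lambda_{t-1}(G)$ for $t\ge1$. By Lemma \ref{lem:concave}, $\mu$ is a partition of $n$. Since $G$ is a subgraph of $D$, we have $\lambda_t(D)\ge\lambda_t(G)=\mu_1+\ldots+\mu_t$ for every $t$.

Given $k$, apply Theorem \ref{thm:general} to $G$ with all weights equal to $1$. Let $\cP$ be the resulting path system and let $s=|\cP|$. As $\cP$ lies in $G$, it misses at least $n-\lambda_s(G)=\sum_{i>s}\mu_i$ vertices. The sets $I_1,\ldots,I_k$ are disjoint and independent in $D$, so
$$\alpha_k(D)\ge\sum_{i=1}^k|I_i|\ge ks+\sum_{i>s}\mu_i\ge\sum_{i\ge1}\min\{\mu_i,k\}.$$
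By \eqref{eq:conjugate}, this is the second inequality of the theorem.
\end{proof}

The dual conjecture now follows by choosing the right value of $k$.

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Let $n=|V(D)|$, let $\mu$ be given by Theorem \ref{thm:shape}, and put $k=\mu_t$. If $k=0$, then $\lambda_t(D)\ge\mu_1+\ldots+\mu_t=n\ge\chi_t(D)$. So suppose that $k\ge1$. We have $\mu_i\ge k$ for $i\le t$ and $\mu_i\le k$ for $i>t$. Hence, by Theorem \ref{thm:shape} and \eqref{eq:conjugate},
$$\alpha_k(D)\ge kt+\sum_{i>t}\mu_i\ge kt+n-\lambda_t(D).$$
Take $k$ disjoint independent sets that cover $\alpha_k(D)$ vertices, and extend them to a proper colouring by giving every other vertex a colour of its own. Each of the $k$ sets contributes at most $t$ to the sum defining $\chi_t(D)$, and each further colour contributes $1$. Thus
$$\chi_t(D)\le kt+n-\alpha_k(D)\le\lambda_t(D),$$
as required.
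\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ramsey}]
Apply Theorem \ref{thm:shape} to the spanning subgraph $D$ formed by the red edges. The first inequality is the statement about red paths. A non-empty independent set of $D$ spans a blue tournament, and every tournament has a Hamilton path. So at most $k$ disjoint blue paths suffice to cover $\alpha_k(D)$ vertices, and the second inequality gives the statement about blue paths.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

We have shown that the non-trivial halves of the theorems of Greene and Kleitman and of Greene hold in every directed graph. Each of the parameters $\pi_k$, $\alpha_k$, $\chi_t$ and $\lambda_t$ is NP-hard to compute, already for $k=t=1$. Nevertheless, a pair of objects witnessing Theorem \ref{thm:main} can be found efficiently.

\begin{thm}\label{thm:algorithm}
There is a polynomial-time algorithm which, given a directed graph $D$ and a positive integer $k\le|V(D)|$, finds a partition $\cP$ of $V(D)$ into paths and $k$ disjoint independent sets that cover at least $\sum_{P\in\cP}\min\{|P|,k\}$ vertices.
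\end{thm}

\begin{proof}
The procedure in Lemma \ref{lem:dfs} finds $G$ and $F$ in polynomial time. The Hungarian method (see \cite[Chapter~17]{schrijver}) finds, in polynomial time, the matching $M$ and the integral function $y$ used in the proof of Theorem \ref{thm:general}. The paths are read off from $M$, and $I_i$ consists of the vertices of $X_i\cap Y_i$ that have no descendant in $X_i\cap Y_i$.
\end{proof}

We have not proved the stronger conjecture of Berge \cite{berge}. It asserts that for every path partition $\cP$ attaining $\pi_k(D)$ there are $k$ disjoint independent sets such that each $P\in\cP$ meets $\min\{|P|,k\}$ of them. Nor have we proved the corresponding strengthening of Theorem \ref{thm:dual}, conjectured by Aharoni, Hartman and Hoffman \cite{ahh}. Our argument falls short of these statements in two places. An optimal family of paths in $D$ may use edges outside the DFS subgraph. Moreover, Lemma \ref{lem:key} controls only the size of the independent set, and says nothing about how it is distributed among the paths.

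The first of these obstacles disappears if we are free to choose the partition. A natural next step is therefore the weak form of Berge's conjecture (see \cite{hartman}). Does every directed graph have, for every $k$, some path partition $\cP$ and $k$ disjoint independent sets such that each $P\in\cP$ meets $\min\{|P|,k\}$ of them?

\end{document}
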